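# Online reinforcement learning with linear action values in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the action-value function of every policy is linear in known features. We show that a near-optimal policy can be learned in polynomial time from online interaction alone, with stochastic transitions and with no simulator, coverage assumption or optimization oracle. This answers a question of Weisz, György and Szepesvári. It suffices that the *advantage* functions be approximately linear. The algorithm runs natural policy gradient on exploration rewards obtained by forecasting the score vector of an episode.

## 1. Problem and result

Müller, Çaycı and Montúfar [1] study natural policy gradient (NPG) flows with function approximation. Their bound multiplies the error in the gradient by a distribution mismatch: the square root of the $\chi^2$-divergence between the optimal and the current state-action distributions. Bounds for Kakade's NPG contain similar factors [2]. These factors can be exponential in the horizon. With sampled gradients, such bounds therefore give no polynomial-time guarantee, even if the features represent every value function exactly. We show that good features alone are enough.

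### Setting

An episodic Markov decision process (MDP) has disjoint layers of states $\mathcal S_1,\dots,\mathcal S_H$ and actions $\{0,\dots,A-1\}$. The initial state and the transitions are random. Rewards are random, lie in $[0,1/H]$, and have means $r(s,a)$. We take the layers to be countable only to avoid questions of measurability.

A *policy* is a randomized Markov policy. Its value is $J(\pi)$ and its action-value function is $Q^\pi$.

The learner can only run episodes from the initial distribution. At the current state $s$ it sees features $\phi(s,a)\in\mathbb R^d$, scaled so that $\|\phi(s,a)\|\le 1/2$. Put
$$x(s,a)=\phi(s,a)-\phi(s,0).$$

**Assumption L.** There are a known $B\ge1$ and a number $\zeta\ge0$ with the following property. For every policy $\pi$ and layer $h$, some $\theta_h^\pi$ with $\|\theta_h^\pi\|\le B$ satisfies
$$\big|Q^\pi(s,a)-Q^\pi(s,0)-\langle x(s,a),\theta_h^\pi\rangle\big|\le\zeta\qquad\text{for all }s\in\mathcal S_h\text{ and all }a.$$

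For $\zeta=0$, this says that the advantage function of $\pi$ is linear in $\phi(s,a)-\mathbb E_{a'\sim\pi(\cdot|s)}\phi(s,a')$. That is the compatible function approximation condition of log-linear NPG, imposed here on all policies.

Assumption L follows from *linear $Q^\pi$-realizability*, meaning $Q^\pi=\langle\phi,\theta_h^\pi\rangle$ for all $\pi$. It is weaker, because $Q^\pi$ may contain an arbitrary nonlinear function of the state.

**Theorem 1.** There is an absolute constant $C$ such that the following holds. Let $\varepsilon,\delta\in(0,1)$ and set
$$D=dH+1,\qquad R=\big\lceil C D^{13}\varepsilon^{-8}\log^5(3AB/\delta)\big\rceil .$$
Suppose Assumption L holds with $\zeta\le R^{-8}$. The algorithm of Section 3 uses $R^{O(1)}$ episodes and $A\cdot R^{O(1)}$ operations. With probability at least $1-\delta$, it returns a policy $\hat\pi$ with
$$J(\hat\pi)\ge\max_\pi J(\pi)-\varepsilon .$$

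Operations are counted in the real-number model, with square roots, exponentials and random draws at unit cost. The bounds do not depend on the number of states and are polylogarithmic in $B$.

### Previous results

Du, Kakade, Wang and Yang [3] asked whether linear $Q^\pi$-realizability permits sample-efficient online learning. Weisz, György and Szepesvári [4] proved that it does, and left polynomial running time as an open problem [4, Table 1]. The best earlier results known to me under this assumption are the following.

| Work | Guarantee | Restriction |
|---|---|---|
| Yin et al. [5] | polynomial time | needs a simulator with resets |
| Weisz, György, Szepesvári [4] | $\tilde O(H^{11}d^7/\varepsilon^2)$ samples, for rewards in $[0,1]$ | computationally inefficient |
| Mhammedi [6] | polynomially many samples and oracle calls | needs a cost-sensitive classification oracle, which is efficient for constant $d$ |
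| Ke, Zhang, Wang [7] | polynomial time | deterministic transitions |
| Zheng [8] | polynomial time | offline, so there is no exploration |

Theorem 1 has none of these restrictions, and its assumption is weaker.

Polynomial-time online algorithms are known for linear MDPs [9, 10]. They are also known under linear Bellman completeness, by Golowich and Moitra [11] for constantly many actions and by Fan [12] in general. Neither class contains the $Q^\pi$-realizable MDPs [13]. If only the optimal action-value function is linear, there is no polynomial-time algorithm unless NP = RP [14].

### Idea of the proof

The usual exploration bonuses do not have linear values, so regression cannot optimize them. A bonus is safe if it is supported on states where the choice of action matters. But those states depend on an unknown parameter $\theta^*$, and the learner may not yet have seen any reward.

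Let $Z$ be the score vector of an exploratory episode and $s$ a state in that episode. We measure how much the action at $s$ matters by a quadratic form $g(s)\ge0$ in $\theta^*$, whose matrix $M(s)$ is known. For every bounded $f$, Assumption L places $\mathbb E[Zf(s)g(s)]$ in an unknown set $\mathcal W$ of safe reward parameters. Think of $\mathcal W$ as a subspace.

We compute forecasts $p$ of $Z$ from $s$ that satisfy
$$\mathbb E[(Z-p)p^\top\otimes M(s)]\approx0.$$
This condition does not involve $\theta^*$. Yet it implies
$$\mathbb E[g\,pp^\top]\approx\mathbb E[g\,Zp^\top].$$
The right side has its columns in $\mathcal W$, and the left side is a second-moment matrix. Hence the *individual* forecasts lie near $\mathcal W$ wherever $g$ is appreciable. We cannot tell which forecasts these are, so we use every forecast as a reward. We then show that one of the resulting policies finds new states, unless nothing relevant is left to find.

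This use of calibration is the new step. The other ingredients are adapted from earlier work:

- Lemma 2, matrix-valued test functions, and a growing preconditioner that gives logarithmic dependence on $B$ follow ideas of [4].
- Running NPG from a growing policy cover follows [10].
- The forecaster is an instance of defensive forecasting [15], in the variational-inequality form of [16].
- Spanners of mean features were used for exploration in [17].

## 2. Preliminaries

Norms are Euclidean, or Frobenius for matrices. For a bounded reward function $u(s,a)$, write $J_u$ and $Q_u^\pi$ for its values and put
$$\Delta_u^\pi(s,a)=Q_u^\pi(s,a)-Q_u^\pi(s,0).$$
We omit the subscript when $u=r$. The notation $f(s,\pi)$ means the average of $f(s,a)$ over $a\sim\pi(\cdot|s)$. The policy $\pi^0$ always plays $0$.

We use five standard facts.

**(F1) Performance difference [18].**
$$J_u(\pi)-J_u(\pi')=\sum_h\mathbb E^\pi\big[\Delta_u^{\pi'}(s_h,\pi)-\Delta_u^{\pi'}(s_h,\pi')\big].$$

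**(F2) Online linear optimization [19, 20].** Over $k$ rounds, exponential weights on at most $A$ actions, with gains in $[-W,W]$ and step $1/(W\sqrt k)$, has regret at most $W\sqrt k(1+\log A)$. Projected gradient ascent on a ball of radius $R$, with gain vectors of norm at most $W$ and step $2R/(W\sqrt k)$, has regret at most $2RW\sqrt k$. Both bounds hold for every sequence of gains.

**(F3) Spanners [21].** A finite set of vectors of rank $k$ contains $k$ vectors that express every member with coefficients in $[-1,1]$. With $[-2,2]$ in place of $[-1,1]$, such vectors can be found in a number of passes over the set that is polynomial in the dimension.

**(F4) Concentration [22].** If $X_1,\dots,X_N$ are adapted Euclidean random vectors with $\|X_i\|\le b$, then
$$\Pr\Big(\Big\|\frac1N\sum_i\big(X_i-\mathbb E[X_i\mid\text{past}]\big)\Big\|>b\xi\Big)\le2e^{-N\xi^2/8}.$$

**(F5) John's theorem, in a weak form.** For a bounded symmetric convex set $\mathcal W\subset\mathbb R^D$ with $D\ge2$, there is a centered, possibly degenerate, ellipsoid $\mathcal E$ with $D^{-1}\mathcal E\subseteq\mathcal W\subseteq\mathcal E$.

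### Rewards with linear advantages

Let $\Theta_h$ be the convex hull of all the vectors $\pm\theta_h^\pi$. Since $Q^\pi\in[0,1]$ and $\zeta\le1$,
$$|\langle x(s,a),\theta\rangle|\le2\qquad(s\in\mathcal S_h,\ \theta\in\Theta_h).\tag{1}$$

Call a reward $u$ **$c$-linear** if, for every policy $\pi$, there are parameters $\theta_h\in c\Theta_h$ with
$$|\Delta_u^\pi(s,a)-\langle x(s,a),\theta_h\rangle|\le c\zeta\qquad\text{for all }h,\ s\in\mathcal S_h,\ a.$$
The true reward is $1$-linear. If each $u_i$ is $c_i$-linear, then a finite sum $\sum b_iu_i$ is $\sum|b_i|c_i$-linear.

**Lemma 2.** The following rewards, paid only at layer $t$, are $4$-linear:

(a) any function $f(s)$ with $|f(s)|\le\max_a|\langle x(s,a),\theta_t^{\pi'}\rangle|$, where $\pi'$ is a fixed policy;

(b) the function $\langle x(s,a),\theta\rangle$, for any $\theta\in\Theta_t$.

*Proof.* (a) At each $s\in\mathcal S_t$ choose action distributions $\mu^+,\mu^-$ with
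$$f(s)=\langle x(s,\mu^+)-x(s,\mu^-),\theta_t^{\pi'}\rangle .$$
To do so, let one of them play $0$ and let the other mix $0$ with an action attaining the maximum. The required sign determines which is which. Then $\tilde f(s)=Q^{\pi'}(s,\mu^+)-Q^{\pi'}(s,\mu^-)$ satisfies $|\tilde f-f|\le\zeta$.

Fix $\pi$. On layers $h\ge t$ we have $\Delta_f^\pi=0$. Let $\pi^\pm$ follow $\pi$ before layer $t$, use $\mu^\pm$ at layer $t$, and follow $\pi'$ afterwards. On layers $h<t$, the rewards before layer $t$ cancel, so
$$\Delta_{\tilde f}^\pi=\Delta^{\pi^+}-\Delta^{\pi^-}.$$
This is within $2\zeta$ of $\langle x,\theta_h^{\pi^+}-\theta_h^{\pi^-}\rangle$ and within $2\zeta$ of $\Delta_f^\pi$. The parameter lies in $2\Theta_h$.

(b) By taking linear combinations, we may assume $\theta=\theta_t^{\pi'}$. Call the reward $u$ and fix $\pi$. Then $\Delta_u^\pi$ vanishes after layer $t$ and equals $\langle x,\theta\rangle$ at layer $t$. Before layer $t$ it equals $\Delta_f^\pi$ for $f(s)=\langle x(s,\pi),\theta\rangle$, and (a) applies. ∎

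## 3. The algorithm

Set
$$\alpha=R^{-3/4},\qquad L=R^8,\qquad N=R^{54}.$$
The exponents are chosen for ease of verification.

### 3.1 The design

The algorithm keeps a positive definite $d\times d$ matrix $\Sigma_h$ for each layer. Initially $\Sigma_h=(BL)^{-2}I$, and these matrices only increase.

Write $\mathbb R^D=\mathbb R\oplus(\mathbb R^d)^H$, and let $e_0$ be the unit vector in the first summand. For $s\in\mathcal S_h$, let $y(s,a)\in\mathbb R^D$ equal $\Sigma_h^{-1/2}x(s,a)$ in block $h$ and zero elsewhere. (A Cholesky factor may replace the square root, since this only rotates coordinates.)

- An action is **allowed** at $s$ if $\|y(s,a)\|\le1$. Action $0$ is always allowed.
- A policy is **restricted** if it plays only allowed actions.
- A state is a **frontier state** if some action is not allowed there.
- A state is an **outlier** if $\|y(s,a)\|>L$ for some $a$.

Let $\bar a(s)$ maximize $\|y(s,a)\|$. At a frontier state put
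$$\omega(s)=\|y(s,\bar a(s))\|^{-2},\qquad M(s)=\frac1d\sum_{a\in\mathcal B(s)}y(s,a)y(s,a)^\top .$$
Here $\mathcal B(s)$ indexes a spanner of $\{y(s,a)\}_a$ with coefficients in $[-2,2]$, computed by a fixed deterministic procedure. Thus $|\mathcal B(s)|\le d$. At all other states put $\omega(s)=0$ and $M(s)=0$.

The algorithm also keeps a list of **probes** $(\pi_j,h_j,\bar a_j,\omega_j)$, $j=1,\dots,n$, which is initially empty. A probe consists of a policy, a layer, and the functions $\bar a$ and $\omega$ as they were when the probe was created. Since the matrices only increase, at all later times
$$\omega_j(s)\,\|y(s,\bar a_j(s))\|^k\le1\qquad(k=0,1,2).\tag{2}$$

### 3.2 The experiment $\mathrm{Exp}(\pi)$

Draw $j$ uniformly from $\{0,\dots,n\}$ and run one episode.

- If $j=0$, follow $\pi$ and set $Z=(n+1)e_0$.
- If $j\ge1$, follow $\pi_j$ until reaching a state $s$ in layer $h_j$. Draw a uniform sign $\tau$. Play $\bar a_j(s)$ if $\tau=1$ and play $0$ otherwise. Then follow $\pi$. Set
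$$Z=2(n+1)\,\tau\,\omega_j(s)\,y(s,\bar a_j(s)).$$

For each $j$, the behavior is a Markov policy. We call these $n+1$ policies the *components* of the experiment.

Let $G_u$ be the sum of the rewards $u$ from layer $h_j$ onwards, with $h_0=1$. For $u=r$ we use the observed rewards. Define
$$w_u(\pi)=\mathbb E_{\mathrm{Exp}(\pi)}[ZG_u].$$

### 3.3 The planner $\mathrm{NPG}(u)$

Start with $v_1=0$. For $k=1,\dots,N$, define the restricted log-linear policy
$$\pi^{(k)}(a|s)\ \propto\ \mathbf 1\{a\text{ is allowed at }s\}\exp\langle y(s,a),v_k\rangle .$$
Let $\hat w_k$ be the average of $ZG_u$ over $N$ fresh runs of $\mathrm{Exp}(\pi^{(k)})$, and set
$$v_{k+1}=v_k+\frac{\hat w_k}{HR^2\sqrt N}.$$
Return the $\pi^{(k)}$ with the largest estimated value $\langle e_0,\hat w_k\rangle$.

This is Kakade's NPG, with the compatible regression carried out under the probes. We apply it to $r$ and to the rewards
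$$u_p(s,a)=\langle y(s,a),p\rangle,\qquad p\in\mathbb R^D.$$

### 3.4 The forecaster

The input is a sequence of pairs $(s^1,Z^1),\dots,(s^N,Z^N)$. Let $T(s,p)$ be the tensor $M(s)\otimes(1,p)$ written as a column vector, except that $T(s,p)=0$ if $s$ is an outlier. Let $\operatorname{Proj}$ be the projection onto the ball of radius $R$ in $\mathbb R^D$.

Start with the zero matrix $K_0$. For $i=1,\dots,N$, compute the **forecasts** $p_{i,1},\dots,p_{i,N^2}$ by
$$p_{i,1}=0,\qquad p_{i,l+1}=\operatorname{Proj}\Big(p_{i,l}+\frac{K_{i-1}T(s^i,p_{i,l})}{(2NRL^2)^2}\Big),$$
and then set
$$K_i=K_{i-1}+\frac1{N^2}\sum_{l=1}^{N^2}(Z^i-p_{i,l})\,T(s^i,p_{i,l})^\top .$$
The forecasts at step $i$ depend only on $s^i$ and the earlier pairs.

### 3.5 The main loop

Each round consists of the following steps.

1. Run $\mathrm{Exp}(\pi^0)$ independently $N$ times. For each layer $t$, apply the forecaster to the $N$ resulting pairs $(s_t,Z)$.
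2. If one of these episodes visited an outlier, choose one such state $s\in\mathcal S_h$. Add $\omega(s)\,x(s,\bar a(s))\,x(s,\bar a(s))^\top$ to $\Sigma_h$ and start a new round.
3. For every forecast $p$, compute $\pi_p=\mathrm{NPG}(u_p)$.
4. The *candidates* are the policies $\pi_p$ and the components of $\mathrm{Exp}(\pi^0)$. Run each candidate for $N$ episodes. Suppose that, for some candidate $\pi$ and layer $h$, the state $s_h$ is a frontier state in at least $\alpha N$ of them. For one such pair, create the probe $(\pi,h,\bar a,\omega)$ and add to $\Sigma_h$ the average over these $N$ episodes of
$$\omega(s_h)\,x(s_h,\bar a(s_h))\,x(s_h,\bar a(s_h))^\top.\tag{3}$$
Then start a new round.
5. If there is no such pair, return $\mathrm{NPG}(r)$.

Only step 5 uses the true rewards.

## 4. Analysis of the components

Put $\beta=R^{-7}$ and $\xi=R^{-10}$. Numerical inequalities below use $R\ge CD^{13}$ and $R\ge\log(3AB/\delta)$, with $C$ sufficiently large.

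### 4.1 Running time

**Lemma 3.** Steps 2 and 4 make fewer than $R/3$ updates in total.

*Proof.* For $F\succeq0$ we have $\det(\Sigma+F)\ge(1+\operatorname{tr}\Sigma^{-1}F)\det\Sigma$. This trace equals $1$ in step 2. In step 4 it equals the observed frequency of frontier states. So each update multiplies $\prod_h\det\Sigma_h$ by at least $1+\alpha$.

Each added matrix is at most $I$. After $k$ updates, therefore,
$$k\log(1+\alpha)\le dH\log(1+kB^2L^2).$$
For $k=\lceil R/3\rceil$ this would give $R^{1/4}/6\le D(1+2\log B+17\log R)$. That is false for large $C$, since $R^{1/5}\ge C^{1/5}D\log(3B)$ and $R^{1/20}\ge\max\{1,(\log R)/20\}$. ∎

Each round calls the planner at most $HN^3+1$ times, so at most $N^6$ episodes are used in total. At each layer, every policy that we run uses action $0$, a stored restricted log-linear rule, or the coin toss of a probe. The total time is therefore $A\cdot R^{O(1)}$.

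Lemma 3 gives $2(n+1)\le R$. By (2), in $\mathrm{Exp}(\pi)$ with $\pi$ restricted,
$$\|Z\|\le R,\qquad\|ZG_r\|\le R,\qquad\|ZG_{u_q}\|\le HR\|q\|\quad(q\in\mathbb R^D).\tag{4}$$
The last bound uses (2) with $k=2$ for the reward at the probed layer. All later actions are allowed.

### 4.2 The good event

Fix a deterministic optimal policy $\pi^*$. For $s\in\mathcal S_h$ put
$$\theta_h^*=\theta_h^{\pi^*},\qquad\rho(s)=\max_a|\langle x(s,a),\theta_h^*\rangle|.$$

The following objects refer to the design of the current round. For $b\in\mathbb R$ and $\theta=(\theta_1,\dots,\theta_H)$, write
$$[b,\theta]=(b,\Sigma_1^{1/2}\theta_1,\dots,\Sigma_H^{1/2}\theta_H).$$
Then $\langle y(s,a),[b,\theta]\rangle=\langle x(s,a),\theta_h\rangle$ for $s\in\mathcal S_h$. Define
$$\mathcal W=\{[b,\theta]:|b|\le1,\ \theta_h\in\Theta_h\text{ for all }h\},\qquad \vartheta=[0,\theta^*],\qquad g(s)=\vartheta^\top M(s)\vartheta .$$
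The function $g$ vanishes off the frontier. By (1), the spanner property and Cauchy–Schwarz,
$$0\le g\le2\rho\le4\ \text{ everywhere},\qquad\rho\le2d\sqrt g\ \text{ at frontier states}.\tag{5}$$

In a run of the forecaster, let $\bar p_i(s)$ be the mean of the forecasts that would be issued at step $i$ if $s^i=s$. This function is determined by the first $i-1$ pairs, and $\|\bar p_i(s)\|\le R$.

Apply (F4) to each of the following averages, conditionally on everything that precedes its batch of episodes.

| Where | Quantity averaged | Bound $b$ |
|---|---|---|
| each planner iteration | $ZG_u$ | $HR^2$ |
| each candidate and layer | the frontier indicator | $1$ |
| each candidate and layer | the matrix (3), multiplied on both sides by $\Sigma_h^{-1/2}$ | $1$ |
| each forecaster run | $g(s^i)$ | $4$ |
| each forecaster run | $g(s^i)\,Z^i\,(1,\bar p_i(s^i))^\top$ | $8R^2$ |

There are at most $N^5$ such averages. With probability at least $1-2N^5e^{-N\xi^2/8}\ge1-\delta$, each is within $b\xi$ of the average of its conditional means. **We assume this event from now on.**

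### 4.3 Estimation and planning

**Lemma 4.** Every $w\in\mathcal W$ satisfies $\|w\|^2\le2R$. If $u$ is $c$-linear and $\theta$ denotes its parameters for a policy $\pi$, then
$$\big\|w_u(\pi)-[J_u(\pi),\theta]\big\|\le c\beta .$$

*Proof.* Let $\hat F_j$ be the matrix added when probe $j$ was created. Let $F_j$ be the expectation of the corresponding matrix (3) under $\pi_j$. Write
$$\Sigma_h=\Lambda_h+\sum_{j:h_j=h}\hat F_j,$$
where $\Lambda_h$ consists of the initial matrix and the updates from step 2.

Let $\theta_h\in\Theta_h$. Outliers have $\omega<L^{-2}$, so (1) and Lemma 3 give
$$\theta_h^\top\Lambda_h\theta_h\le(1+4R/3)L^{-2}\le2R^{-15}.$$
Also $\theta_h^\top\hat F_j\theta_h\le4$ when $h_j=h$. Hence $\|w\|^2\le1+2HR^{-15}+4n\le2R$ on $\mathcal W$.

For the second claim, rescale so that $c=1$. The coordinate of $w_u(\pi)$ along $e_0$ is $J_u(\pi)$. Averaging over $j$ and $\tau$ shows that block $h$ equals
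$$\sum_{j:h_j=h}\mathbb E^{\pi_j}\Big[\omega_j(s_h)\,\Sigma_h^{-1/2}x(s_h,\bar a_j(s_h))\,\Delta_u^\pi(s_h,\bar a_j(s_h))\Big].$$
Replace $\Delta_u^\pi$ by $\langle x,\theta_h\rangle$. By (2), this changes the whole vector by at most $n\zeta$. Block $h$ becomes
$$\Sigma_h^{-1/2}\sum_{j:h_j=h}F_j\theta_h=\Sigma_h^{1/2}\theta_h-\Sigma_h^{-1/2}\Lambda_h\theta_h-\sum_{j:h_j=h}\Sigma_h^{-1/2}(\hat F_j-F_j)\theta_h .$$

Since $\Lambda_h\preceq\Sigma_h$, the second term has norm at most $(\theta_h^\top\Lambda_h\theta_h)^{1/2}$. The inequalities $\pm(\hat F_j-F_j)\preceq\xi\Sigma_h$ held when probe $j$ was created, and they persist as $\Sigma_h$ grows. So each term of the last sum has norm at most $\xi\sqrt{2R}$. The total error is at most
$$n\zeta+H\sqrt{2R^{-15}}+n\xi\sqrt{2R}\le\beta.\qquad∎$$

**Lemma 5.** Let $\hat\pi$ be the output of a call $\mathrm{NPG}(u)$ made by the algorithm. Let $\bar u$ be $c$-linear with $c\ge1$, and suppose that $\|w_u(\pi)-w_{\bar u}(\pi)\|\le\kappa$ for all restricted $\pi$. Then every restricted $\pi$ satisfies
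$$J_{\bar u}(\pi)-J_{\bar u}(\hat\pi)\le4H\kappa+13Hc\beta .$$

*Proof.* Put $\eta=\kappa+3c\beta$. The sampling error of $\hat w_k$ is at most $HR^2\xi\le\beta$. By Lemma 4, for every $k$ and every allowed pair $(s,a)$,
$$\big|\langle e_0,\hat w_k\rangle-J_{\bar u}(\pi^{(k)})\big|\le\eta,\qquad\big|\langle y(s,a),\hat w_k\rangle-\Delta_{\bar u}^{\pi^{(k)}}(s,a)\big|\le\eta.$$
At each state, the planner runs exponential weights over the allowed actions. The gains $\langle y(s,a),\hat w_k\rangle$ are bounded by $HR^2$, by (4). Hence (F1) and (F2) give
$$\frac1N\sum_k\big(J_{\bar u}(\pi)-J_{\bar u}(\pi^{(k)})\big)\le\frac{H^2R^2(1+\log A)}{\sqrt N}+2H\eta\le\beta+2H\eta .$$
Selecting the iterate with the largest estimated value costs at most a further $2\eta$. ∎

### 4.4 Calibration

**Lemma 6.** Every run of the forecaster has $\|K_N\|/N\le7R^{-9}$.

*Proof.* For $\|p\|\le R$ we have $\|T(s,p)\|\le2RL^2$. Put $b=4R^2L^2$. Then $\|K_i-K_{i-1}\|\le b$, and so
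$$\|K_{i-1}T(s^i,p)\|\le W:=\frac{Nb^2}{2R}.$$
The inner loop is projected gradient ascent for $N^2$ steps with step size $2R/(WN)$. Apply (F2) with comparator $Z^i$:
$$\langle K_{i-1},K_i-K_{i-1}\rangle=\frac1{N^2}\sum_l\big\langle K_{i-1}T(s^i,p_{i,l}),\,Z^i-p_{i,l}\big\rangle\le\frac{2RW}{N}=b^2 .$$
Thus $\|K_i\|^2\le\|K_{i-1}\|^2+3b^2$. It follows that $\|K_N\|/N\le b\sqrt{3/N}\le7R^{-9}$. ∎

## 5. The algorithm does not stop too early

In the final round, none of the polynomially many candidates reaches the frontier often. We now deduce that *no* restricted policy often reaches a frontier state at which the action matters.

**Proposition 7.** In the final round, every restricted policy $\pi$ and every layer $t$ satisfy
$$\mathbb E^\pi[g(s_t)]\le10D^{5/4}R^{-1/4}.$$

*Proof.* Fix $t$. Let $\nu$ be the law of the pair $(s,Z)=(s_t,Z)$ under $\mathrm{Exp}(\pi^0)$. Let $\hat{\mathbb E}$ denote the uniform average over the triples $(s,Z,p)=(s^i,Z^i,p_{i,l})$ from the forecaster run for layer $t$. Put
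$$\Gamma=\hat{\mathbb E}[g(s)\,pp^\top].$$
For a restricted policy $\pi$ put
$$m(\pi)=e_0+\sum_h\mathbb E^\pi[y(s_h,a_h)].$$
The summands lie in different blocks, so $\|m(\pi)\|\le\sqrt{H+1}\le\sqrt D$.

**Step 1: consequences of Assumption L.** Let $f:\mathcal S_t\to[-1,1]$ be arbitrary. By (5) and Lemma 2(a), the reward $fg$ paid at layer $t$ is $8$-linear, and $|J_{fg}|\le4$.

We have $\mathbb E_\nu[Zfg]=w_{fg}(\pi^0)$. Indeed, if $h_j\le t$, then $G_{fg}=f(s_t)g(s_t)$. If $h_j>t$, then $G_{fg}=0$, and $Zf(s_t)g(s_t)$ has conditional mean zero because of the independent sign $\tau$. Lemma 4 therefore gives
$$\operatorname{dist}\big(\mathbb E_\nu[Zfg],\,8\mathcal W\big)\le8\beta.\tag{6}$$

Let $\theta$ be the parameters of $fg$ for $\pi^0$. By (F1) with $\pi'=\pi^0$, the value $J_{fg}(\pi)$ is within $8H\zeta$ of $\langle m(\pi),[J_{fg}(\pi^0),\theta]\rangle$. Using Lemma 4 again, every restricted $\pi$ satisfies
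$$\big|\langle m(\pi),\mathbb E_\nu[Zfg]\rangle-\mathbb E^\pi[f(s_t)g(s_t)]\big|\le9\sqrt D\,\beta.\tag{7}$$
Both (6) and (7) hold simultaneously for all $f$, so $f$ may depend on the sample.

**Step 2: transfer to the forecasts.** In the final round no $s^i$ is an outlier. Contract the factor $M(s^i)$ in $K_N$ with $\vartheta\vartheta^\top$, whose norm is at most $2R$ by Lemma 4. Lemma 6 gives
$$\big\|\hat{\mathbb E}[g\,(Z-p)(1,p)^\top]\big\|\le14R^{-8}\le\beta .$$
Let $\bar p=\frac1N\sum_i\bar p_i$, a function of $s$ with norm at most $R$. On the good event,
$$\big\|\hat{\mathbb E}[g\,Z(1,p)^\top]-\mathbb E_\nu[g\,Z(1,\bar p(s))^\top]\big\|\le8R^2\xi\le\beta .$$
In $\mathbb E_\nu$ the function $\bar p$ is held fixed. Combining these two bounds gives, for every $v\in\mathbb R^D$,
$$\big\|\hat{\mathbb E}[gp]-\mathbb E_\nu[Zg]\big\|\le2\beta,\qquad\big\|\Gamma v-\mathbb E_\nu[Z\langle\bar p,v\rangle g]\big\|\le2\beta\|v\|.\tag{8}$$

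Let $\pi$ be restricted. Applying (7) with $f=1$, and then (8), gives
$$\mathbb E^\pi[g(s_t)]\le\hat{\mathbb E}\big[g\,\langle m(\pi),p\rangle\big]+11\sqrt D\,\beta.\tag{9}$$
Applying (7) with $f=\langle\bar p,m(\pi)\rangle/(R\sqrt D)$, and using (8) and $g\ge0$, gives
$$m(\pi)^\top\Gamma\,m(\pi)\le R\sqrt D\;\mathbb E^\pi[g(s_t)]+11DR\beta.\tag{10}$$
Finally, for a unit vector $v$, applying (6) with $f=\langle\bar p,v\rangle/R$, and then (8), gives
$$\operatorname{dist}(\Gamma v,\,8R\mathcal W)\le10R\beta.\tag{11}$$

**Step 3: the planner succeeds on the forecasts that matter.** Take an ellipsoid $\mathcal E$ for $\mathcal W$ as in (F5). Let $U$ be the span of its semi-axes of length at least $R^{-5}$, and let $\Pi$ be the orthogonal projection onto $U^\perp$. Then:

- every $w\in\mathcal W$ has $\|\Pi w\|\le R^{-5}$;
- every $q\in U$ with $\|q\|\le R$ lies in $DR^6\,\mathcal W$.

Sum $v^\top\Gamma v$ over an orthonormal basis of $U^\perp$. By (11) and the first property,
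$$\hat{\mathbb E}\big[g\,\|\Pi p\|^2\big]=\operatorname{tr}(\Pi\Gamma)\le D(8R^{-4}+10R\beta)\le18DR^{-4}.$$
Since $g\le4$, Cauchy–Schwarz gives
$$\hat{\mathbb E}\big[g\,\|\Pi p\|\big]\le9\sqrt D\,R^{-2}.\tag{12}$$

Now take any forecast $p$ and put $q=p-\Pi p$. By the second property and Lemma 2(b), the reward $u_q$ is $c$-linear with $c=4HDR^6$. By (4), Lemma 5 applies to $u=u_p$ and $\bar u=u_q$ with $\kappa=HR\|\Pi p\|$. For restricted $\pi$ it yields
$$\langle m(\pi)-m(\pi_p),q\rangle=J_{u_q}(\pi)-J_{u_q}(\pi_p)\le4H^2R\|\Pi p\|+52H^2D/R.$$
Replacing $q$ by $p$ on the left costs at most $2\sqrt D\|\Pi p\|$. So
$$\langle m(\pi)-m(\pi_p),p\rangle\le5H^2R\|\Pi p\|+52H^2D/R.$$
Multiply by $g$, average, and use (9) and (12). For every restricted $\pi$,
$$\mathbb E^\pi[g(s_t)]\le\hat{\mathbb E}\big[g\,\langle m(\pi_p),p\rangle\big]+254D^3/R.\tag{13}$$

**Step 4: the stopping rule bounds the remaining term.** No probe was created in this round. So every candidate is at a frontier state in layer $t$ with probability at most $\alpha+\xi\le2\alpha$. Its expectation of $g(s_t)$ is therefore at most $8\alpha$.

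The components of $\mathrm{Exp}(\pi^0)$ are candidates, so
$$\hat{\mathbb E}g\le8\alpha+4\xi\le9\alpha .$$
The policies $\pi_p$ are restricted candidates, so (10) gives
$$m(\pi_p)^\top\Gamma\,m(\pi_p)\le9R\sqrt D\,\alpha .$$

By (F3), choose at most $D$ vectors $m_k$ from the finite set $\{m(\pi_p)\}$ that express all its members with coefficients in $[-1,1]$. Then
$$\begin{aligned}
\hat{\mathbb E}\big[g\,\langle m(\pi_p),p\rangle\big]&\le\sum_k\hat{\mathbb E}\big[g\,|\langle m_k,p\rangle|\big]\\
&\le\sum_k\sqrt{\hat{\mathbb E}g\cdot m_k^\top\Gamma m_k}\\
&\le9D^{5/4}\alpha\sqrt R=9D^{5/4}R^{-1/4}.
\end{aligned}$$
Substitute this into (13) and use $254D^3/R\le R^{-1/4}$. ∎

## 6. Proof of Theorem 1

Section 4.1 gives the bounds on episodes and time. It remains to bound the suboptimality on the good event.

Use the design of the final round. Let $\pi^\dagger$ play $\pi^*(s)$ when that action is allowed, and $0$ otherwise. This policy is restricted, and it differs from $\pi^*$ only at frontier states. By (F1), Assumption L, (5), Jensen's inequality and Proposition 7,
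$$\begin{aligned}
J(\pi^*)-J(\pi^\dagger)&=\sum_t\mathbb E^{\pi^\dagger}\Big[\mathbf 1\{\pi^*(s_t)\text{ is not allowed}\}\,\Delta^{\pi^*}(s_t,\pi^*(s_t))\Big]\\
&\le H\zeta+2d\sum_t\sqrt{\mathbb E^{\pi^\dagger}[g(s_t)]}\\
&\le H\zeta+7D^{13/8}R^{-1/8}.
\end{aligned}$$

Lemma 5 with $u=\bar u=r$, $c=1$ and $\kappa=0$ shows that the output satisfies $J(\pi^\dagger)-J(\hat\pi)\le13H\beta$. Therefore
$$J(\pi^*)-J(\hat\pi)\le14H\beta+7C^{-1/8}\varepsilon\le\varepsilon$$
for a sufficiently large absolute constant $C$. ∎

## 7. Scope

The theorem establishes polynomial-time learnability. The degree of the polynomial is very large, the algorithm is not practical as stated, and it does not improve the sample bound of the inefficient algorithm in [4]. The planner uses Kakade's geometry rather than the state-action geometry of [1].

Two questions are not answered here. The first is whether polynomial time is compatible with an $\varepsilon^{-2}$ sample rate. The second is whether it suffices to impose Assumption L on log-linear policies only. Lemma 2 uses it for all policies.
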